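\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sh}{\mathsf h}
\newcommand{\e}{\epsilon}

\title{Self-generated transporters and black hole formation\\
for the Einstein--scalar field equations near anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherically symmetric Einstein--massless scalar field equations in
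$3+1$ dimensions, with negative cosmological constant and reflecting boundary
conditions. We prove the anti-de Sitter instability conjecture for this system:
there are smooth, compactly supported perturbations of size $\e\to0$ whose
evolution is regular for a time of order $\e^{-2}$ and then forms a trapped
sphere. The size is measured in a norm strictly above the scale invariant
regularity. We also prove that anti-de Sitter space is Lyapunov unstable in
Sobolev norms of arbitrarily high order. The proof rests on an exact transport
normal form and on a sign condition for the resonant average of the metric along
the periodic null geodesic flow.
\end{abstract}

\section{Introduction and main result}

This paper concerns the Einstein--massless scalar field system in $3+1$ dimensions,
\begin{equation}\label{ESF}
{\rm Ric}(\mathbf g)+3\,\mathbf g=2\,d\phi\otimes d\phi ,\qquad \Box_{\mathbf g}\phi=0 .
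\end{equation}
All solutions are spherically symmetric and satisfy the reflecting (Dirichlet)
condition at conformal infinity. The ground state, with $\phi=0$, is anti-de
Sitter space (AdS). We want to show that a small perturbation of it can send
energy to shorter and shorter scales, until a black hole forms.

Dafermos and Holzegel \cite{DH} conjectured that AdS is unstable in this sense
(see also \cite{And}). Bizo\'n and Rostworowski \cite{BR} gave numerical evidence
for the system \eqref{ESF}: they observed a turbulent cascade, followed by
collapse at a time of order $\e^{-2}$ for data of size $\e$. Since then
\eqref{ESF} has been the standard model for the problem. Moschidis proved the
conjecture for null dust with an inner mirror \cite{Mos20} and for massless Vlasov
matter \cite{Mos23}. In these two theorems matter consists of particles, and the
data are small in a scale invariant topology. For \eqref{ESF}, as far as we know,
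the following questions have remained unanswered.
\begin{itemize}
\item[(Q1)] Do arbitrarily small perturbations of AdS collapse, when smallness is
measured in a norm stronger than the scale invariant ones?
\item[(Q2)] Is AdS unstable in Sobolev norms of high order?
\end{itemize}
We show that the answer to both is yes.

The starting point is an idea of Maspero \cite{Mas22}. If a linear system has
equally spaced frequencies, its classical flow is periodic. A time periodic
perturbation is then a \emph{transporter}, meaning that it drives energy to high
frequencies, as soon as its resonant average along that flow has a nonzero Poisson
bracket with the unperturbed Hamiltonian. Radial waves on AdS have frequencies
$3,5,7,\dots$, and all radial light rays have period $\pi$. Equation \eqref{ESF}
is autonomous, so the transporter has to be the gravitational field of the
solution itself. We produce it with a train of pulses at dyadic scales, arranged
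so that the averaged bracket is positive on the ray that closes the train.

\subsection{Main result}

Following \cite{BR}, we write
\[
\mathbf g=\frac1{\cos^2x}\Big(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,\mathbf g_{\mathbb S^2}\Big),
\qquad 0\le x<\frac\pi2 ,
\]
and normalize time by $\delta(t,\pi/2)=0$. The area radius is $r=\tan x$. Put
\[
V:=Ae^{-\delta},\qquad U=(q,p):=\tan x\,\big(\phi_x,\ \phi_t/V\big),\qquad \rho:=q^2+p^2,
\]
and $w:=\tan x+\cot x$, $\nu:=\cos^3x/\sin x$. With a prime for $\pa_x$, the
equations of \cite{BR} read
\begin{gather}
q_t=(Vp)'-wVp,\qquad p_t=(Vq)'+wVq, \label{wave}\\
\delta=\int_x^{\pi/2}\nu\rho\,dy,\qquad A=1-\nu m,\qquad m'=A\rho,\qquad m(t,0)=0 .\label{constr}
\end{gather}
They imply $m_t=2AVpq$. The function $m$ is twice the renormalized Hawking mass.
The free datum is $U_0=U(0,\cdot)$, and AdS is $U=0$. A sphere of symmetry is
\emph{trapped} if $r$ is strictly decreasing in both future null directions. We
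fix $I:=[\pi/8,3\pi/8]$.

\begin{theorem}\label{thm:main}
The following holds for \eqref{wave}--\eqref{constr}.
\begin{itemize}
\item[(i)] \emph{Black hole formation.} There are $\gamma,C>0$ such that for every
integer $n\ge1$ there is a smooth datum $U_0$, supported in $I$, with
\begin{equation}\label{small}
\|U_0\|_{W^{1,1}}+\|U_0\|_{C^{\gamma}}+\|U_0\|_{H^{1/2+\gamma}}\le Cn^{-1/2}
\end{equation}
and the following properties. The solution is regular, with $A\ge1/2$, up to a time
$t_*\in[n/C,Cn]$. The future Cauchy development of the slice $\{t=t_*\}$ contains
a trapped sphere.
\item[(ii)] \emph{Growth of Sobolev norms.} For every integer $k\ge1$ and every
$K>1$ there are a smooth datum $U_0$, supported in $I$, and a time $T$ such that
the solution exists on $[0,T]$ and
\[
\|U_0\|_{H^k}\le K^{-1},\qquad \|U(T)\|_{H^1(0,\pi/2)}+\|U(T)\|_{H^k(I)}\ge K .
\]
\end{itemize}
\end{theorem}

Some comments are in order.
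\begin{enumerate}
\item By the Raychaudhuri equation, $r$ keeps decreasing along the outgoing light
cone of a trapped sphere. The sphere therefore lies in a black hole region.
\item The norms of $U$ in $W^{1,1}$, $L^\infty$ and $H^{1/2}$ are critical for the
scaling of the equations near the centre. The first corresponds to
Christodoulou's bounded variation class \cite{Chr93}. Thus \eqref{small} is a
subcritical smallness condition. In particular $\phi$ is initially small in
$C^{1,\gamma}$.
\item With $\e=n^{-1/2}$ we have $t_*\approx\e^{-2}$, the time scale found in \cite{BR}.
\item The data in (ii) are supported away from the centre and from infinity, so
the choice of weights there plays no role. The final norm is finite, by Lemma
\ref{lem:lwp}. The case $k=1$ is the regularity $\phi\in H^2$ of the local theory
of Holzegel and Smulevici \cite{HS}.
\item The exponent $\gamma$ is small. We do not prove collapse for data that are
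small in $H^k$ with $k$ large, and we prove nothing about the vacuum equations.
\end{enumerate}

The proof has three steps. In Section \ref{sec:nf} we use a transformation that
turns \eqref{wave} into a transport equation along light rays, with no linear
error. We deduce a normal form that holds uniformly in the number of reflections
and in the number of scales: at each scale $s$ the profile is only compressed, by a
factor $\Lambda(t,s)$. In Section \ref{sec:pos} we prove the positivity statement
that takes the place of the Mourre estimate of \cite{Mas22}: in every period, each
pulse compresses all the smaller ones. In Section \ref{sec:eff} we find that the
accumulated interaction $S$ at the scale $e^{-y}$ solves a Riccati equation
$S'=-2\alpha S+\mathsf kS^2$, with $\mathsf k\approx1$. We tune the amplitude so
that the smallest scales are far more compressed in the last period than in all
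the earlier ones. A final tiny pulse is then harmless for $n$ periods and collapses
in the next one. Since the transporter is rough and depends on the solution, we
integrate along rays and do not apply the theorems of \cite{Mas22}.

Several other ideas come from earlier work. The exchange of energy between nested
beams near the centre, and its use to prepare a last collapsing beam, are due to
Moschidis \cite{Mos20,Mos23}, whose results are the closest to ours. We understand
that he has also announced a version for a conformally coupled scalar field, at
scale invariant regularity. Here it is the uniformity of the normal form that
gives subcritical norms and item (ii). The resonant approximation of \eqref{ESF}
was studied numerically in \cite{BMR}. Letting many scales act together while each
remains perturbative is familiar from the work of Bourgain--Li \cite{BL} and
Elgindi \cite{El} on the Euler equations. The passage from a large distortion of the
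flow to (ii) follows Koch \cite{Koch}. The criterion for trapped spheres is
Christodoulou's \cite{Chr91}, adapted to a negative cosmological constant.

Finally, transporters generated by the solution have been used to obtain large
growth of Sobolev norms for a quasilinear Schr\"odinger equation \cite{MM} and for
water waves with constant vorticity \cite{LMMT}. For cascades in the cubic
Schr\"odinger equation on the torus, see \cite{CKSTT,Chen}.

\section{The transport form of the equations}

We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, and $a\approx b$
if $a\lesssim b\lesssim a$.

\paragraph{The metric.} Let $\mu:=me^{-\delta}$. From \eqref{constr},
\begin{equation}\label{Vprime}
\mu'=\rho e^{-\delta},\qquad V'=-\nu'\mu=-\frac{\nu'}{\nu}\,(e^{-\delta}-V),\qquad
V=\nu\int_0^x(1/\nu)'e^{-\delta}dy .
\end{equation}
Here $-\nu'/\nu=(1+2\sin^2x)w$. Thus $V$ is an average of $e^{-\delta}$. It is
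positive and nondecreasing, $V(\pi/2)=1$, and $0<A\le1$. In the norm
$\|\mathsf v\|_{\mathcal M}:=\|\mathsf v\|_\infty+\|\mathsf v'/w\|_\infty$, two
such functions satisfy
\begin{equation}\label{VM}
\|V-\bar V\|_{\mathcal M}\lesssim\|\delta-\bar\delta\|_\infty .
\end{equation}

\paragraph{The Cauchy problem.} Let $\cH:=H^1_0((0,\pi/2);\R^2)$. The next lemma
is proved in Appendix \ref{app:lwp}.

\begin{lemma}\label{lem:lwp}
Every $U_0\in\cH$ gives a unique maximal solution in
$C([0,T_{\max});\cH)\cap C^1([0,T_{\max});L^2)$, which depends continuously on
$U_0$. If $T_{\max}<\infty$, then $\sup_x\rho/x$ and $\|U\|_{H^1}$ are unbounded.
If all the time derivatives at $t=0$, computed from the equation, belong to $\cH$,
then $U\in C^\infty([0,T_{\max});\cH)$ and $U$ is smooth for $0<x<\pi/2$. This is
the case when $U_0\in C_c^\infty(0,\pi/2)$.
\end{lemma}

\paragraph{Unfolding.} We use a form of the classical Darboux transformation. Put
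\[
h_e:=\int_x^{\pi/2}\cot y\;q\,dy,\qquad h_o:=\int_0^x\tan y\;p\,dy,\qquad
Q:=q-h_e,\qquad P:=p-h_o .
\]
By \eqref{wave}, $\cot x\,q_t=(\cot x\,Vp)'$ and $\tan x\,p_t=(\tan x\,Vq)'$.
Hence $\pa_th_e=-\cot x\,Vp$ and $\pa_th_o=\tan x\,Vq$, which gives
\[
Q_t=VP'+V'p,\qquad P_t=VQ'+V'q .
\]
Extend $q,h_e,Q$ evenly and $p,h_o,P$ oddly to $\xi\in[-\pi/2,\pi/2]$, and then to
$\R$ so that they change sign under $\xi\mapsto\xi+\pi$. Extend $V$ as an even
$\pi$-periodic function. It is $C^1$, because $\rho=o(x)$ at the centre. The
functions
\[
z:=q+p,\qquad h:=h_e+h_o,\qquad f:=z-h=Q+P
\]
belong to $H^1_{loc}(\R)$ and satisfy
\begin{equation}\label{transport}
f_t-Vf_\xi=V_\xi\,(f+h),\qquad h_\xi=-\cot\xi\;q+\tan\xi\;p .
\end{equation}
For $V=1$ the evolution of $f$ is an exact translation. Since
$(\sin x\,h_e)'=-\cos x\,Q$ and $(\cos x\,h_o)'=\sin x\,P$, we also have
\begin{equation}\label{inverse}
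h_e=-\frac1{\sin x}\int_0^x\cos y\;Q\,dy,\qquad
h_o=-\frac1{\cos x}\int_x^{\pi/2}\sin y\;P\,dy=\frac1{\cos x}\int_0^x\sin y\;P\,dy .
\end{equation}
The first two formulas define an operator $\sh$ with $h=\sh f$. By Hardy's
inequality it is bounded on $L^2$, $L^4$ and $L^\infty$.

\paragraph{Estimates at a fixed time.} Let $B_x:=[-x,x]$ for $0<x\le\pi/3$, and
$B_x:=[-\pi,\pi]$ for $\pi/3<x\le\pi/2$. For $c\in\R$ put
\[
b=b(x,c):=\Big(\frac1x\int_{B_x}|f-c|^4\Big)^{1/4},\qquad V^*(x):=\max_{B_x}V,\qquad
\Xi_c:=V_\xi\,(h+c).
\]

\begin{lemma}\label{lem:fixed}
Item (i) always holds, and (ii)--(iv) hold if $A\ge1/2$ everywhere.
\begin{itemize}
\item[(i)] $\int_{B_x}z^4\lesssim xb^4$ and $1-A(x)\lesssim b^2$. If $x\le\pi/3$,
then $|h(\pm x)+c|\lesssim b$.
\item[(ii)] $|V_\xi(\pm x)|\lesssim V(x)b^2/x$ and $|\Xi_c(\pm x)|\lesssim V(x)b^3/x$.
\item[(iii)] On an interval contained in $B_x$ at distance $\gtrsim x$ from $\pi\Z$,
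the $C^{1/2}$ seminorms of $V_\xi$ and $\Xi_c$ are
$\lesssim V^*(x)b^2x^{-3/2}$ and $\lesssim V^*(x)b^3x^{-3/2}$ respectively.
\item[(iv)] If $x\le\pi/3$, then
$V_\xi(x)\gtrsim V(x)x^{-2}\inf_{c}\int_{-x}^x(f-c)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $y\le\pi/3$, the first and last formulas in \eqref{inverse} give
$|h(\pm y)+c|\lesssim y^{-1}\int_{-y}^y|f-c|$. As $z=(f-c)+(h+c)$, Hardy's
inequality gives the bound on $z$ for $x\le\pi/3$. For $x>\pi/3$ we have
$|c|+\|f\|_{L^4}\lesssim b$, because $f$ has mean zero on $[-\pi,\pi]$. Then
$\|z\|_{L^4}\lesssim b$, and $|h+c|\lesssim b\,|\cos\xi|^{-1/4}$ away from $\pi\Z$.
In both cases $m(x)\le\int_0^x\rho\lesssim xb^2$, and (i) follows.

If $A\ge1/2$, then $V\le e^{-\delta}\le2V$. By \eqref{Vprime}, at radius $y$,
\[
|V'|\lesssim V\,\frac{m\cos^2y}{y^2},\qquad
|V''|\lesssim V\Big(\frac{m\cos y}{y^3}+\frac{\rho\cos^2y}{y^2}\Big).
\]
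The first bound gives (ii). For (iii), use these bounds, item (i) and the formula
for $h_\xi$ to estimate $V_{\xi\xi}$ and
$\pa_\xi\Xi_c=V_{\xi\xi}(h+c)+V_\xi h_\xi$ in $L^2$ on the interval. The powers of
$\cos y$ absorb the singularities of $h$ and $h_\xi$ at $\pm\pi/2$.

Finally, $f(\xi)+h_e(x)=z(\xi)-\int_{|\xi|}^x\cot y\,q\,dy-h_o(\xi)$ for
$|\xi|\le x\le\pi/3$. The dual Hardy inequality gives
$\int_{-x}^x(f+h_e(x))^2\lesssim\int_0^x\rho\le2m(x)$. This proves (iv).
\end{proof}

\section{Normal form along the light rays}\label{sec:nf}

Fix a base point $\xi_0\in(0,\pi/2)$, a smallest scale $s_0\in(0,1)$, and
$\kappa:=1/100$. We label the light rays by $v\in\R$:
\[
X_t=-V(t,X),\quad X(0,v)=\xi_0+v,\qquad J:=1/X_v,\qquad F(t,v):=f(t,X(t,v)).
\]
Let $|\cdot|_\pi$ be the distance to $\pi\Z$. The ray $v$ is at radius
$x=|X|_\pi$, and the labels $v$ and $v+\pi$ describe the same ray. By
\eqref{transport},
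\begin{equation}\label{rays}
\pa_t\log J=V_\xi(X),\qquad \pa_tF=V_\xi(X)\,\big(F+h(X)\big).
\end{equation}
The factor $J$ is the gain in frequency along the ray. If $\omega$ is the variable
dual to $\xi$, then $V_\xi$ is, up to sign, the Poisson bracket of the symbol
$V\omega$ with $\log|\omega|$. Its integral over one period is the analogue of the
bracket in \cite{Mas22}.

We call the ray $v=0$ the \emph{edge}, and $\la v\ra:=\max(|v|_\pi,s_0)$ the
\emph{scale} of $v$. We write $\varrho(s,s'):=\max(s/s',s'/s)$.

\begin{definition}
Two labels $v,v'\in\R$ are \emph{neighbours} if $\varrho(\la v\ra,\la v'\ra)\le2$
and $|v-v'|\le2\max(\la v\ra,\la v'\ra)$. We then put
$d(v,v'):=(|v-v'|/\la v\ra)^{1/2}$. An \emph{envelope} is a function
$\fa:[s_0,\pi/2]\to(0,\infty)$ with $\fa(s)\le\varrho(s,s')^\kappa\fa(s')$ for all
$s,s'$. A datum is \emph{admissible} for $\fa$ if, for all neighbours,
\[
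|F(0,v)-F(0,v')|\le\fa(\la v\ra)\,d(v,v').
\]
\end{definition}

Let $\tau(t)$ be the label of the ray at the centre, so that $X(t,\tau(t))=0$ and
$\dot\tau=V(t,0)J(t,\tau)>0$. Put $\sigma(t):=\la\tau(t)\ra$. For $i\ge0$, the
$i$-th \emph{passage} is the time interval on which $|\tau-i\pi|\le\pi/2$. Define
\begin{equation}\label{Lambda}
\Lambda(t,s):=\exp\int_0^t\mathbf 1_{\{\sigma(t')>s\}}V_\xi\big(t',X(t',0)\big)\,dt',
\qquad a(t,s):=\fa(s)\Lambda(t,s),\qquad \ell(t,s):=\frac s{\Lambda(t,s)} .
\end{equation}
We shall see that $a$ and $\ell$ are the amplitude and the length of the part of
$f$ at scale $s$.

Consider a solution on $[0,T]$. In the $i$-th passage, $a(t,s)$ is constant on the
interval of times where $\sigma(t)\le s$. Let $L_i(s)$ be the square of this
constant, and put $L_i(s):=0$ if there is no such time in $[0,T]$. Finally, set
\[
L(t):=a(t,\sigma(t))^2,\qquad S(s):=\sum_iL_i(s),\qquad
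\Theta(s):=\sup_{s'}S(s')\varrho(s,s')^{-1/5}.
\]
During the $i$-th passage, $L(t)=L_i(\sigma(t))$.

\begin{proposition}[Normal form]\label{prop:nf}
There is an absolute constant $\theta_0>0$ with the following property. Consider a
solution on $[0,T]$ with admissible datum, and assume
$\sup S\le\theta\le\theta_0$. Then, on $[0,T]$:
\begin{itemize}
\item[(i)] For neighbours $v,v'$ and $s=\la v\ra$, one has
$|\log(J(t,v)/\Lambda(t,s))|\lesssim\theta$ and
\[
\Big|\frac{F(t,v)-F(t,v')}{J(t,v)}-\big(F(0,v)-F(0,v')\big)\Big|
\lesssim\Theta(s)\,\fa(s)\,d(v,v').
\]
\item[(ii)] $|V_\xi(t,X(t,0))|\lesssim L\dot\tau/\sigma$, and
$|\log(\Lambda(t,s)/\Lambda(t,s'))|\lesssim\int_s^{s'}S(\sigma)\,d\sigma/\sigma$ for $s<s'$.
\item[(iii)] $1-A\lesssim\theta$, $\ \sigma^{3\kappa}\lesssim\dot\tau\lesssim\sigma^{-\kappa}$,
and $\rho/x$ is bounded by a constant depending only on $s_0$.
\end{itemize}
The implicit constants do not depend on $T$, $\xi_0$, $s_0$ or $\fa$.
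\end{proposition}

\begin{proof}
We argue by continuity in time, assuming that
\begin{equation}\label{boot}
\Big|\log\frac{J(t,v)}{\Lambda(t,\la v\ra)}\Big|\le1,\qquad
\frac{|F(t,v)-F(t,v')|}{J(t,v)}\le2\fa(\la v\ra)d(v,v'),\qquad
\frac{\Lambda(t,s)}{\Lambda(t,s')}\le2^\kappa
\end{equation}
for all neighbours $v,v'$ and whenever $\varrho(s,s')\le2$. These inequalities are
strict at $t=0$, and (i)--(ii) improve them if $\theta_0$ is small. In Steps 1--3
the time is fixed and omitted.

\smallskip\noindent\emph{Step 1: oscillation of $f$.} By \eqref{boot},
$\Lambda(s)\lesssim\varrho(s,s')^\kappa\Lambda(s')$ and
$a(s)\lesssim\varrho(s,s')^{2\kappa}a(s')$. Also $\Lambda(\pi/2)=1$. Integrating
$X_v=1/J$, we see that the labels $|v|\le s$ fill an interval of length
$\approx\ell(s)$. For the same reason, neighbours of scale $\approx s$ satisfy
$|X(v)-X(v')|\approx\ell(s)d(v,v')^2$. We claim that for $s=\la v\ra$ and
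$0<R\le2\pi$,
\begin{equation}\label{osc}
\Big(\frac1R\int_{|\xi-X(v)|\le R}|f-F(v)|^4\Big)^{1/4}\lesssim
a(s)\min\Big\{\Big(\frac R{\ell(s)}\Big)^{1/2},\Big(\frac R{\ell(s)}\Big)^{3\kappa}\Big\}.
\end{equation}
If $R/\ell(s)$ is small, all the labels involved are neighbours of $v$, and
\eqref{osc} follows from \eqref{boot}. Otherwise choose $s'\ge s$ with
$\ell(s')\approx R$. A label $v''$ in the domain of integration has scale
$s''\lesssim s'$. Join $v$ to $v''$ by a chain of neighbours that goes up to the
scale $s'$ and down to $s''$, with boundedly many steps at each dyadic scale. This
gives
\[
|F(v'')-F(v)|\lesssim a(s)\,(s'/s)^{2\kappa}(s'/s'')^{2\kappa}.
\]
The points of scale $\approx s''$ have measure $\lesssim R\,(s''/s')^{1-\kappa}$.
Since $8\kappa<1-\kappa$, we can sum over dyadic $s''$. As
$s'/s\lesssim(R/\ell(s))^{1/(1-\kappa)}$, we get \eqref{osc}.

\smallskip\noindent\emph{Step 2: the metric.} Taking $v=\tau$ in \eqref{osc} gives
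\begin{equation}\label{centre}
b(x,f(0))^2\lesssim L\,x/\ell(\sigma)\qquad\text{for }x\lesssim\ell(\sigma).
\end{equation}
For $x\ge\ell(\sigma)$, choose $s\ge\sigma$ with $\ell(s)=x$, and a label $v$ of
scale $s$ with $|X(v)|\lesssim x$. Then $b(x,F(v))\lesssim a(s)$. For $s\ge\sigma$
the number $a(s)^2$ is one of the $L_i(s)$, so it is at most $\theta$. Lemma
\ref{lem:fixed}(i) now gives $1-A\lesssim\theta$, hence $A\ge1/2$. Item (ii) of
that lemma gives $xV'/V\lesssim\theta\min(1,x/\ell(\sigma))$, and therefore
\begin{equation}\label{lapse}
V(0)\le V^*(x)\lesssim V(0)\big(1+x/\ell(\sigma)\big)^\kappa .
\end{equation}
The bounds on $\dot\tau$ follow from $\dot\tau\approx V(0)\Lambda(\sigma)$ and
$V(\pi/2)=1$. Note also that
\begin{equation}\label{unit}
V(0)/\ell(\sigma)\approx\dot\tau/\sigma .
\end{equation}
The edge is at radius $\lesssim\ell(\sigma)$. So \eqref{centre}--\eqref{unit} and
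Lemma \ref{lem:fixed}(ii) give the first bound in (ii). By \eqref{boot}, the
$C^{1/2}$ norm of $f$ is bounded in terms of $s_0$. By \eqref{inverse}, so is
$\rho/x$. This proves (iii).

\smallskip\noindent\emph{Step 3: the remainders.} Let $v,v'$ be neighbours. Write
$s=\la v\ra$, $X=X(v)$, $X'=X(v')$, $d=d(v,v')$, $c=F(v')$ and
$\varrho=\varrho(s,\sigma)$. After shifting both labels by a multiple of $\pi$, we
may assume $|X'|\le\pi/2$. By \eqref{rays},
\[
\pa_t\log\frac{J(v)}{\Lambda(s)}=V_\xi(X)-\mathbf 1_{\{\sigma>s\}}V_\xi(X(0))=:E_1,
\qquad
J(v)\,\pa_t\frac{F(v)-F(v')}{J(v)}=\Xi_c(X)-\Xi_c(X')=:E_2 .
\]
We claim that
\begin{equation}\label{rem}
|E_1|\lesssim\mathsf r,\qquad |E_2|\lesssim\mathsf r\,a(s)\,d,\qquad
\mathsf r:=L\,\frac{\dot\tau}\sigma\,\varrho^{-1/4}.
\end{equation}

Suppose first that $s\ge\sigma/8$. Both rays are at radius $\lesssim\ell(s)$. For
$x\lesssim\ell(s)$, \eqref{lapse} and \eqref{unit} give
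\[
V^*(x)\,a(s)^2/\ell(s)\lesssim L\,\frac{\dot\tau}{\sigma}\,\varrho^{-1+7\kappa}\lesssim\mathsf r .
\]
By \eqref{osc}, $b(x,c)\lesssim a(s)(x/\ell(s))^{1/2}$ for
$|X'|\le x\lesssim\ell(s)$. Lemma \ref{lem:fixed}(ii) then gives, at $\xi=X'$ and
by symmetry at $\xi=X$,
\begin{equation}\label{point}
|V_\xi|\lesssim\mathsf r,\qquad
|V_\xi z|\lesssim\mathsf r\,a(s)\big(|\xi|_\pi/\ell(s)\big)^{1/2}.
\end{equation}
The second term of $E_1$ is present only if $s\approx\sigma$, and then Step 2 bounds
it. Thus $|E_1|\lesssim\mathsf r$. Let $\bar x$ be the larger of the two radii. If
$|X-X'|\le\bar x/2$, the bound on $E_2$ follows from Lemma \ref{lem:fixed}(iii)
with $x=\bar x$. Otherwise $\bar x\lesssim\ell(s)d^2$, and we apply \eqref{point} to
each term of
\[
E_2=(V_\xi z)(X)-(V_\xi z)(X')-V_\xi(X)\big(F(v)-F(v')\big).
\]

Suppose next that $s<\sigma/8$. Then $X$, $X'$ and the nearest copy of the edge lie
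in an interval of length $\lesssim\ell(s)$, at distance $\approx\ell(\sigma)$ from
$\pi\Z$. Apply Lemma \ref{lem:fixed}(iii) with $x\approx\ell(\sigma)$. We have
\[
b(x,c)\lesssim a(s)\varrho^{4\kappa},\qquad a(s)^2\lesssim L\varrho^{4\kappa},\qquad
\ell(s)/\ell(\sigma)\lesssim\varrho^{-1+\kappa}.
\]
This gives \eqref{rem}, because $16\kappa-(1-\kappa)/2<-1/4$.

\smallskip\noindent\emph{Step 4: integration in time.} In one passage, $\sigma$
takes each value in $(s_0,\pi/2)$ at most twice, with $|\dot\sigma|=\dot\tau$.
While $\sigma=s_0$, the label $\tau$ covers an interval of length at most $2s_0$.
The second bound in (ii) therefore follows from the first. Moreover
\[
\int_0^t\mathsf r\,dt'\le2\int_{s_0}^{\pi/2}S(\sigma)\varrho(s,\sigma)^{-1/4}\frac{d\sigma}\sigma
+2S(s_0)\varrho(s,s_0)^{-1/4}\lesssim\Theta(s)\le\theta .
\]
Integrating \eqref{rem}, and using $a(s)/J(v)\approx\fa(s)$, we obtain (i).
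\end{proof}

\section{Positivity of the resonant average}\label{sec:pos}

We now choose the data. Let $\xi_0=\pi/4$, and fix a nonzero
$\chi\in C_c^\infty(1/2,1)$. Let $s_1$ be a small absolute dyadic number, to be
fixed below. The parameters are $\e>0$, $\alpha\in(0,\kappa]$, a dyadic number
$s_*<s_1$ and an integer $\Delta\ge0$. Put
\[
s_0:=2^{-\Delta}s_*,\qquad
\fa(s):=\begin{cases}\e s^\alpha,& s\ge s_*,\\
\e s_*^\alpha(s_*/s)^\kappa,& s_0\le s\le s_* .\end{cases}
\]
Let $\mathcal D$ consist of $s_0$ and of the dyadic numbers in $[s_*,s_1]$. Define
\begin{equation}\label{data}
\Psi(x):=\sum_{s\in\mathcal D}\fa(s)\,s^2\chi\Big(\frac{\pi/4-x}s\Big),\qquad
U_0:=\tfrac12\big(\Psi''-\cot x\,\Psi',\ \Psi''+\tan x\,\Psi'\big).
\end{equation}
Then $2h_e=-\cot x\,\Psi'-\Psi$ and $2h_o=\tan x\,\Psi'-\Psi$, so that
$Q=P=\frac12(\Psi''+\Psi)$. Hence
\begin{equation}\label{F0}
F(0,v)=\sum_{s\in\mathcal D}\fa(s)\,(\chi''+s^2\chi)(-v/s),\qquad |v|\le\pi/2 .
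\end{equation}
The pulse of scale $s$ occupies the labels $[-s,-s/2]$, so all the pulses travel
ahead of the edge. We take $\chi$ small enough in $C^3$ that the datum is
admissible. We take $s_1$ so small that, for $s\le s_1$, the function
$\chi''+s^2\chi$ is at distance $\approx1$ from the constants in $L^2(1/2,1)$.

\begin{proposition}\label{prop:pos}
Let $s_1$ be small enough, and let the solution with datum \eqref{data} satisfy
the assumptions of Proposition \ref{prop:nf} with $\theta$ small enough. If
$\tau(t)=i\pi\mp\sigma$ with $s_*\le\sigma\le s_1$, then
\[
V_\xi(t,X(t,0))=\pm\,k_i^\mp(\sigma)\,L_i(\sigma)\,\frac{\dot\tau}\sigma,\qquad
\text{where}\quad k_i^-\approx1,\quad 0\le k_i^+\lesssim\theta^2 .
\]
\end{proposition}

\begin{proof}
Shift the labels by $i\pi$. The edge is at $X(t,0)=\pm x$, where
$x\approx\ell(\sigma)\lesssim\sigma^{1-\kappa}$. The labels of the points of
$[-x,x]$ satisfy $|v|\lesssim\sigma$. We fix $s_1$ so that $x\le\pi/3$ and
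$|v|\le1$ for these labels.

If $\tau=-\sigma$, the edge is at $+x$. The interval $[0,x]$ contains the whole
pulse of scale $s\in(\sigma/2,\sigma]$. Any two labels of this pulse are
neighbours, so Proposition \ref{prop:nf}(i) gives
\[
F(t,v)-F(t,v')=J(t,v)\big(F(0,v)-F(0,v')+O(\theta\fa(s))\big).
\]
Squaring and integrating in $v$ and $v'$, we get
$\inf_c\int_{-x}^x(f-c)^2\gtrsim L\,\ell(\sigma)$. Lemma \ref{lem:fixed}(iv) and
\eqref{unit} give $k_i^-\gtrsim1$. The upper bound is Proposition \ref{prop:nf}(ii).

If $\tau=\sigma$, the edge is at $-x$, so $V_\xi\le0$ there. The labels of $[-x,x]$
now lie in $[0,1]$, where $F(0,\cdot)=0$. For neighbours in this range,
Proposition \ref{prop:nf}(i) gives
$|F(t,v)-F(t,v')|\lesssim\theta\,a(t,\la v\ra)\,d(v,v')$. The proof of \eqref{osc},
with chains inside $[0,1]$, then yields $b(x,f(0))^2\lesssim\theta^2L$. We conclude
by Lemma \ref{lem:fixed}(ii), \eqref{lapse} and \eqref{unit}.
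\end{proof}

\section{Dynamics of the effective equation}\label{sec:eff}

Fix $n\ge1$. We follow the solution with datum \eqref{data} up to the time
$T=t_*$ defined by
\[
\tau(t_*)=n\pi-s_* .
\]
Assume for the moment that it exists up to $t_*$ and that $\sup S\le\theta$, with
$\theta$ small. On $[s_*,s_1]$ we use the variable $y=\log(s_1/s)\in[0,Y]$, where
$Y:=\log(s_1/s_*)$. In this section a prime denotes $d/dy$. For $0\le i\le n$ write
\[
L_i=\fa^2e^{2\lambda_i},\qquad S_i:=L_0+\dots+L_i ,
\]
so that $S=S_n$ on this range. Proposition \ref{prop:nf}(ii) gives
$\lambda_i(0)=O(\theta)$. By \eqref{Lambda} and Proposition \ref{prop:pos},
\begin{equation}\label{eff}
\lambda_i'=k_i^-L_i+\sum_{j<i}(k_j^--k_j^+)L_j\approx S_i .
\end{equation}
Now $L_i'=(-2\alpha+2\lambda_i')L_i$ and
$\frac12S^2\le\sum_iL_iS_i\le S^2$. We obtain the Riccati equation
\begin{equation}\label{ric}
S'=-2\alpha S+\mathsf k(y)S^2,\qquad c_1\le\mathsf k\le C_1,
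\end{equation}
with absolute constants $c_1,C_1>0$. From now on
\[
\alpha:=c_1\theta/8 .
\]

\begin{proposition}\label{prop:eff}
Let $\theta$ be small, $n\ge1$ and $Y\ge1/\alpha$. Suppose that either $\Delta=0$,
or $Y$ is large in terms of $n,\Delta,\theta$. Then there is $\e$, with
$n\e^2\approx\theta$, for which the solution exists up to $t_*\approx n$ and:
\begin{itemize}
\item[(i)] $\sup S=S(s_*)=\theta$;
\item[(ii)] $\log\Lambda(t_*,s_*)\ge c\,\theta Y-1$, with $c>0$ absolute;
\item[(iii)] $\sup_{s_0\le s\le s_*}\sum_{i<n}L_i(s)\to0$ as $Y\to\infty$, for fixed
$n,\Delta,\theta$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Choice of $\e$.} Call an amplitude good if the solution exists up to $t_*$
and $\sup S<\theta$. By Lemma \ref{lem:lwp} this is an open condition, and small
amplitudes are good. Good amplitudes are bounded, since
$S(\pi/2)=(n+1)\fa(\pi/2)^2$. Let $\e$ be the smallest amplitude that is not good.
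For smaller amplitudes, Proposition \ref{prop:nf}(iii) gives
$t_*=\int d\tau/\dot\tau\approx n$ and a uniform bound on $\rho/x$. By Lemma
\ref{lem:lwp}, the solution of amplitude $\e$ also exists up to $t_*\approx n$, and
$\sup S=\theta$.

\smallskip\noindent\emph{Proof of (iii).} Let
$\hat\lambda_i:=\lambda_i-\lambda_i(0)$. As long as
$\hat\lambda_i\ge\hat\lambda_{i-1}-1/10$, we have $L_i\ge L_{i-1}/2$, and
\eqref{eff} gives
\[
\hat\lambda_i'-\hat\lambda_{i-1}'=k_i^-L_i-k_{i-1}^+L_{i-1}\gtrsim L_i>0 .
\]
So this inequality, and $\hat\lambda_i\ge\hat\lambda_{i-1}$, hold on all of $[0,Y]$.
In particular $L_i\le2L_n$ for all $i\le n$, and $\hat\lambda_n'\lesssim nL_n$.
Hence $\hat\lambda_i\le(1-c/n)\hat\lambda_n$ for $i<n$, with $c\in(0,1)$ absolute.
It follows that
\[
L_i(s_*)\lesssim L_n(s_*)^{1-c/n}\,\fa(s_*)^{2c/n}\le e^{-2c\alpha Y/n},\qquad i<n .
\]
For $s_0\le s\le s_*$ we have $L_i(s)\lesssim2^{4\kappa\Delta}L_i(s_*)$, by
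Proposition \ref{prop:nf}(ii). This proves (iii).

\smallskip\noindent\emph{Proof of (i).} By \eqref{ric}, once $S\ge\theta/2$ at a
point of $[0,Y]$, we have $S'\ge2\alpha S$ from there on. So $S<\theta$ on $[0,Y)$.
Since $\alpha Y\ge1$, we also have $S(s_1)<\theta/2$. For $s\ge s_1$ this gives
$S(s)\le2S(s_1)<\theta$. For $s<s_*$ we have $L_n(s)=0$, so $S(s)<\theta$ by (iii).
This last range is empty if $\Delta=0$. The supremum is thus attained at $s_*$.

\smallskip\noindent\emph{Proof of (ii).} If $S<2\alpha/C_1$ at some point of
$[0,Y]$, then $S$ decreases afterwards, which contradicts (i). So $S\approx\theta$
on $[0,Y]$. At $y=0$ this gives $n\e^2\approx\theta$. Integrating \eqref{eff} with
$i=n$ gives (ii).
\end{proof}

\section{Proof of the main theorem}

We need a criterion for collapse, which is proved in Appendix \ref{app:trap}.

\begin{lemma}\label{lem:trap}
Consider smooth characteristic data for \eqref{ESF} on an outgoing and an ingoing
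null segment, issuing from the same sphere. Assume that on both segments $m\ge0$,
and that the derivative of $r$ is positive in the outgoing direction and negative
in the ingoing one. Suppose that along the outgoing segment $r$ increases from
$r_0-l$ to $r_0$, where $2l<r_0\le1$, and that $m$ increases by
\[
D_0>8\,l\log(r_0/l).
\]
Suppose that the ingoing segment reaches a radius smaller than $l$. Then the
development of the data contains a trapped sphere.
\end{lemma}

\paragraph{Proof of (i).} Fix a small absolute constant $\theta$, and put
$\Delta:=\lceil\theta^{-1/2}\rceil$. Then
\begin{equation}\label{Delta}
\theta\Delta\ll1,\qquad \theta\,2^{2\kappa\Delta}\gg\Delta .
\end{equation}
Given $n$, apply Proposition \ref{prop:eff} with $Y$ so large that the supremum in
its item (iii) is at most $\theta2^{-\Delta}$. Put $\gamma:=\alpha/2$. The pulse of
scale $s$ contributes $\lesssim\fa(s)s^{-\gamma}$ to the norms in \eqref{small}.
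The sum over $\mathcal D$ is at most $C(\theta)\e$, which proves \eqref{small}. By
Proposition \ref{prop:nf}, $A\ge1/2$ up to $t_*\approx n$. It remains to find the
trapped sphere. The implicit constants below do not depend on $\theta$.

\smallskip\noindent\emph{Step 1: the solution near $t_*$.} Shift the labels by
$n\pi$, and put
\[
\Lambda_*:=\Lambda(t_*,s_*),\qquad \ell_*:=s_*/\Lambda_*,\qquad \ell_0:=2^{-\Delta}\ell_* .
\]
The length $\ell_*\lesssim s_*^{1-\kappa}$ is small, since $Y$ is large. Consider the
times $t\le t_*$ of the last passage at which $\sigma(t)\le2s_*$. We have
$L_n(s_*)\approx\theta$, and $S\le\theta2^{-\Delta}$ on $[s_0,s_*)$. Proposition
\ref{prop:nf} therefore gives $J(t,v)\approx\Lambda_*$ for $|v|\lesssim s_*$, and
\[
a(t,s)\approx\sqrt\theta\,(s_*/s)^\kappa,\qquad \Theta(s)\le\theta\,(s/s_*)^{1/5}
\qquad(s_0\le s\le s_*).
\]
The function $F(0,\cdot)$ vanishes on $[-s_*/2,-s_0]$. So, for neighbours
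$v,v'\le-s_0$ with $|v|\lesssim s_*$, Proposition \ref{prop:nf}(i) gives
\begin{equation}\label{gap}
|F(t,v)-F(t,v')|\lesssim\sqrt\theta\,(|v|/s_*)^{1/6}\,d(v,v').
\end{equation}
Summing over dyadic scales, $|F(t,v)-f(t,0)|\lesssim\sqrt\theta$ for these labels.
By \eqref{centre} and Lemma \ref{lem:fixed}(i),
$|h+f(t,0)|\lesssim\sqrt\theta$ for $|\xi|\lesssim\ell_*$. Thus
$|z|\lesssim\sqrt\theta$ on these rays. Comparing the labels $v\in[-s_0,0]$ with
their neighbour $-s_0$, we get
\begin{equation}\label{last}
z(t,X(t,v))=J(t,v)\big(F(0,v)+O(\theta\fa(s_0))\big)+O(\sqrt\theta),\qquad -s_0\le v\le0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the outgoing segment.} Let
$x_1:=X(t_*,-2s_0)$ and $x_2:=X(t_*,0)\approx\ell_*$. Follow the outgoing light ray
through $(t_*,x_2)$ backwards, until it meets the ingoing ray $v=-2s_0$. Along it,
\[
\frac{dx}{dt}=V,\qquad \frac{dv}{dx}=2J,\qquad \frac{dm}{dx}=A\rho+2Apq=Az^2 .
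\]
So $x$ varies by $\approx\ell_0$. By \eqref{lapse}, $\tau$ varies by $O(s_0)$, and
Step 1 applies on the whole segment. In the notation of Lemma \ref{lem:trap},
formulas \eqref{F0} and \eqref{last} give
\[
r_0\approx\ell_*,\qquad l\approx\ell_0,\qquad D_0\gtrsim\theta\,2^{2\kappa\Delta}\ell_0 .
\]
Since $\log(r_0/l)\approx\Delta$, the condition on $D_0$ follows from \eqref{Delta}.

\smallskip\noindent\emph{Step 3: the ingoing segment.} We show that the ray
$v=-2s_0$ continues regularly from $(t_*,x_1)$ to the centre. This depends only on
the data on $\{t_*\}\times[0,x_1]$, so we may remove the last pulse.

Take a smooth cutoff $\vartheta$, equal to $1$ on $[-x_1,x_1]$ and supported in
$[-2x_2,X(t_*,-s_0)]$. We require $|\vartheta'|\lesssim1/\ell_*$ for $\xi<0$ and
$|\vartheta'|\lesssim1/\ell_0$ for $\xi>0$. Let $\tilde U_0$ be the datum with
$\tilde z=\vartheta z(t_*)$ on $[-\pi/2,\pi/2]$. It coincides with $U(t_*)$ on
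$[0,x_1]$ and vanishes near $\pi/2$. So it inherits the compatibility conditions of
Lemma \ref{lem:lwp}.

By \eqref{gap}, \eqref{centre} and Lemma \ref{lem:fixed}(i), both $z$ and
$\tilde z$ are $O((\theta|\xi|/\ell_*)^{1/2})$ for $|\xi|\le x_2/2$, and have $L^2$
norm $\lesssim(\theta\ell_*)^{1/2}$ on $[-2x_2,2x_2]$. By \eqref{transport}, $h$ and
$\tilde h$ then have $C^{1/2}$ seminorm $\lesssim(\theta/\ell_*)^{1/2}$ on this
interval. Moreover $\tilde h_\xi=0$ for $|\xi|_\pi>2x_2$. Together with
\eqref{gap} and $|\tilde z|\lesssim\sqrt\theta$, this shows that $\tilde U_0$ is
admissible, with base point $x_2$, smallest scale $\ell_0$, and constant envelope
$C_2\sqrt\theta$, where $C_2$ is absolute.

Follow the new solution for $\tilde\tau\le0$. There is only one passage, and
$\tilde S(s)=C_2^2\theta$ for $s\ge x_2$. As long as $\sup\tilde S\le2C_2^2\theta$,
Proposition \ref{prop:nf}(ii) gives
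\[
\sup\tilde S\le C_2^2\theta\,e^{C\theta\Delta}\le\tfrac32C_2^2\theta .
\]
By continuity, Proposition \ref{prop:nf}(iii) and Lemma \ref{lem:lwp}, the solution
exists until $\tilde\tau=0$, with $A\ge1/2$. The ray from $x_1<x_2$ reaches the
centre before that time. The region inside this ray is a development of the
original data on $\{t_*\}\times[0,x_1]$.

On both segments $m\ge0$ and $A>0$, so the sign conditions of Lemma \ref{lem:trap}
hold. The lemma gives a trapped sphere. It cannot lie in $\{t\le t_*\}$, where
$A\ge1/2$. Hence it lies in the future development of $\{t_*\}\times[0,x_2]$. \qed

\paragraph{Proof of (ii).} Suppose that the statement fails for some $k$ and $K$.
Then every smooth datum supported in $I$, with $\|U_0\|_{H^k}\le1/K$, gives a global
solution with
\begin{equation}\label{absurd}
\|U(t)\|_{H^1(0,\pi/2)}+\|U(t)\|_{H^k(I)}\le K\qquad\text{for all }t\ge0 .
\end{equation}

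\smallskip\noindent\emph{The transporter.} Apply Proposition \ref{prop:eff} with
$\Delta=0$ and $Y$ fixed, and let $n\to\infty$. The datum is $\e$ times a fixed
smooth function, and $\e\to0$. We have $\log J(t_*,0)\ge c\theta Y-2$. Let $t_1$ be
the last time before $t_*$ at which $X(t_1,0)\in\pi/4+\pi\Z$. Since
$L\lesssim\e^2s_0^{-2\kappa}\to0$, Proposition \ref{prop:nf}(ii) gives
$J(t_1,0)/J(t_*,0)\to1$. Choosing first $Y$ and then $n$ large, we obtain a solution
$\bar U$ such that $\|\bar U(0)\|_{H^k}\le1/(2K)$ and $\Gamma:=J(t_1,0)$ is as large
as we wish. From now on $\bar U$ is fixed, and $X,J$ refer to it.

\smallskip\noindent\emph{The test wave.} Choose $\zeta\in C_c^\infty(\R)$ with
$\|\zeta\|_{L^2}=1$, supported so close to $0$ that
$|J(t_1,v)/\Gamma-1|\le1/2$ on its support. For $N$ large, put
$\eta:=N^{-k}/(4K)$. Let $U$ be the solution with datum
\[
\bar U(0,x)+\tfrac\eta2\,\zeta(x-\tfrac\pi4)\cos\big(N(x-\tfrac\pi4)\big)\,(1,1).
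\]
Both $U$ and $\bar U$ satisfy \eqref{absurd}. Define $g$ by
$g(t,X(t,v))=J(t,v)\zeta(v)\cos Nv$ for $|v|\le\pi/2$, and extend it
antiperiodically. Then $g_t=(\bar Vg)_\xi$. As $N\to\infty$, $g$ stays bounded in
$L^\infty$ on $[0,t_1]$ and tends weakly to zero at each time. By \eqref{inverse},
$\sh g\to0$ in $L^2$ at each time.

Write $f-\bar f=\eta(g+R)$. Then $R(0)\to0$ in $L^2$, and \eqref{transport} gives
\[
R_t=(\bar VR)_\xi+\bar V_\xi\,\sh(g+R)
+\eta^{-1}\big((V-\bar V)f_\xi+(V-\bar V)_\xi z\big).
\]
In the rest of this paragraph, constants may depend on $K$, $\bar U$ and $\zeta$.
By \eqref{VM}, \eqref{absurd} and Hardy's inequality, the last term has $L^2$ norm
at most $C\eta^{-1}\|\delta-\bar\delta\|_\infty$. Furthermore
\[
\frac{\delta-\bar\delta}\eta=\frac12\int_{x\le|\xi|\le\pi/2}\nu(|\xi|)
\Big[(z+\bar z)(1+\sh)R+2\bar z\,(1+\sh)g+(z-\bar z)(1+\sh)g\Big]d\xi .
\]
The first term is at most $C\|R\|_{L^2}$. The second tends to zero uniformly in $x$,
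because $\nu\bar z\in L^1$. The third is at most
\[
C\|z-\bar z\|_{L^2}^{1/2}\|z-\bar z\|_{H^1}^{1/2}\le C\sqrt\eta\,(1+\|R\|_{L^2}).
\]
Gronwall's lemma and dominated convergence in time give $R(t_1)\to0$ in $L^2$. Thus
\[
\eta^{-1}(z-\bar z)(t_1)=g(t_1)+o(1)\qquad\text{in }L^2 .
\]

\smallskip\noindent\emph{Conclusion.} Modulo $\pi$, the function $g(t_1)$ is
supported near $\pi/4$, and $\|g(t_1)\|_{L^2}^2\approx\Gamma$ for large $N$. Let
$\mathsf D$ be the finite difference with step $\pi/(N\Gamma)$. Over one step, the
phase $Nv$ changes by $\pi J/\Gamma+o(1)$, and $\pi J/\Gamma\in[\pi/2,3\pi/2]$. Hence
$\|\mathsf D^kg(t_1)\|_{L^2}\gtrsim\sqrt\Gamma$ for large $N$. On the other hand,
\eqref{absurd} bounds the $L^2$ norm of $\mathsf D^k(z-\bar z)(t_1)$ near $\pi/4$ by
$C_kK(N\Gamma)^{-k}$. Letting $N\to\infty$, we get
$\Gamma^{k+1/2}\le C_kK^2$, where $C_k$ depends only on $k$. This is false for
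$\Gamma$ large. \qed

\appendix
\section{Technical results}

\subsection{Proof of Lemma \ref{lem:lwp}}\label{app:lwp}

Write \eqref{wave} as $U_t=\cA(V[U]U)$, where $\cA(q,p):=(p'-wp,\ q'+wq)$. This
operator is skew-symmetric on $\cH$, and
\[
\|\cA U\|_{L^2}^2=\|U'\|_{L^2}^2+2\|p/\cos x\|_{L^2}^2+2\|q/\sin x\|_{L^2}^2
\approx\|U\|_{H^1}^2 .
\]
The solutions of $\cA U=0$ are spanned by $(\cot x,0)$ and $(0,\tan x)$, and none
of them except $0$ is in $L^2$. So $\cA:\cH\to L^2$ is an isomorphism, and $\cA$ is
skew-adjoint.

By Hardy's inequality, multiplication by $\mathsf v$ has norm
$\lesssim\|\mathsf v\|_{\mathcal M}$ on $\cH$. The bilinear map that defines
$\delta$ is bounded from $L^2\times\cH$ to $L^\infty$. By \eqref{Vprime},
\[
|V'|+|xV''|\lesssim\sup\rho/x\lesssim\|U\|_{H^1}^2 .
\]
We deduce three properties, uniformly for $U,\bar U$ in a ball of $\cH$.
\begin{itemize}
\item[(a)] $\cA V$ is skew-adjoint for the scalar product $\la V\cdot,\cdot\ra$, and
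generates a group on $L^2$ of norm at most $e^{|t|\|V'\|_\infty}$.
\item[(b)] $\|\cA(V[U]-V[\bar U])\|_{\cH\to L^2}\le C\|U-\bar U\|_{L^2}$, by \eqref{VM}.
\item[(c)] $\cA(\cA V)\cA^{-1}-\cA V=\cA[\cA,V]\cA^{-1}$ is bounded on $L^2$, with
norm $\lesssim\sup\rho/x$, and is a Lipschitz function of $U\in\cH$.
\end{itemize}
Under these conditions, Kato's theorems \cite[Theorems 6 and 7]{Kato} give a unique
solution in $C(\cH)\cap C^1(L^2)$, for a time that depends only on the ball, with
continuous dependence on the datum. By (a) and (c),
\[
\|\cA U(t)\|_{L^2}\le\|\cA U_0\|_{L^2}\exp\Big(C\int_0^t\sup_x\rho/x\,dt'\Big).
\]
This gives the continuation criterion.

For smoothness, use the iteration
$\pa_tU^{(i+1)}=\cA(V[U^{(i)}]U^{(i+1)})$ that produces the solution. Start it from a
smooth curve with the prescribed time derivatives at $t=0$. Each linear equation
has smooth coefficients, a fixed domain and compatible data, so each iterate is
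smooth in time with values in $\cH$. Put
$E_j^{(i)}:=\|\pa_t^{j+1}U^{(i)}\|_{L^2}+\|\pa_t^jU^{(i)}\|_{H^1}$. On the local
existence interval, $E_0^{(i)}$ is uniformly bounded. Suppose that the same holds
up to the index $j-1$. Then $\|\pa_t^{l}V[U^{(i)}]\|_{\mathcal M}$ is bounded for
$l\le j$, and is at most $C(1+E_j^{(i)})$ for $l=j+1$. Differentiating the equation
$j$ and $j+1$ times gives
\[
E_j^{(i+1)}\le C\big(1+\|\pa_t^{j+1}U^{(i+1)}\|_{L^2}\big),\qquad
\frac d{dt}\|\pa_t^{j+1}U^{(i+1)}\|_{L^2}\le C\big(1+E_j^{(i)}+E_j^{(i+1)}\big).
\]
By Gronwall's lemma, $E_j^{(i)}$ is uniformly bounded on the same interval. So the
limit belongs to $C^\infty(\cH)$. Smoothness for $0<x<\pi/2$ follows by solving
\eqref{wave} for $(VU)'$. \qed

\subsection{Proof of Lemma \ref{lem:trap}}\label{app:trap}

The argument is that of \cite{Chr91}, in the double null form of \cite{AL}. Write
$\mathbf g=-\Omega^2du\,dv+r^2\mathbf g_{\mathbb S^2}$, and put
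$\beta:=4r_v/\Omega^2$ and $Z:=r\phi_u$. The mass is given by
$-\beta r_u=1+r^2-m/r$. The equations \eqref{ESF} imply
\begin{gather*}
\pa_u(\Omega^{-2}r_u)=-r\Omega^{-2}\phi_u^2,\qquad
\beta_v=-4r\Omega^{-2}\phi_v^2,\qquad
r_{uv}=-\frac{\Omega^2}4\Big(\frac m{r^2}+2r\Big),\\
m_u=-\beta Z^2,\qquad m_v=-4\Omega^{-2}r^2r_u\phi_v^2,\qquad Z_v=-r_u\phi_v .
\end{gather*}
We use the extension principle of Dafermos \cite{Daf}. It is proved for scalar
fields with a potential bounded below, which covers a negative cosmological
constant. It says that a smooth solution on a characteristic rectangle minus its
future vertex extends smoothly to that vertex, provided $r_u<0<r_v$ and $\inf r>0$.

Let the data be given on $\{u_0\}\times[v_1,v_2]$ and on $[u_0,u_1)\times\{v_1\}$,
with $0<\inf r<l$ on the second segment. Suppose that no sphere of the development
is trapped. The first equation gives $r_u<0$, and so $r_v\ge0$. Also $m_v\ge0$, so
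$m\ge0$ and $r_{uv}<0$. A zero of $r_v$ would thus be followed by trapped spheres,
and therefore $r_v>0$. By the extension principle, the solution exists on the whole
rectangle.

Let the subscripts $1,2$ denote values at $v_1,v_2$, and put $D(u):=m_2-m_1$. Since
$r_{uv}<0$, we have $r_2-r_1\le l$. So $r_2$ reaches the value $2l$, and until then
$r_1\ge r_2/2$. From $0<1+r^2-m/r\le2$ we get $D\le m_2\le2r_2$ and
\[
\pa_v\log\beta=-\frac{m_v}{r(1+r^2-m/r)}\le-\frac{m_v}{2r_2},\qquad\text{so}\qquad
\beta_1\ge\Big(1+\frac D{2r_2}\Big)\beta_2 .
\]
As $|r_u|$ increases and $\beta$ decreases with $v$, the Cauchy--Schwarz inequality
gives
\[
(Z_2-Z_1)^2\le D\int_{v_1}^{v_2}\frac{|r_u|\,r_v}{\beta r^2}\,dv
\le\frac{D\,|\pa_ur_2|\,l}{\beta_2\,r_1r_2}.
\]
Therefore, wherever $D>0$,
\[
-\pa_uD=\beta_2Z_2^2-\beta_1Z_1^2\le\beta_2\Big(1+\frac{2r_2}D\Big)(Z_2-Z_1)^2
\le8\,l\,\frac{|\pa_ur_2|}{r_2}.
\]
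When $r_2=2l$ we have $D\le4l$. Integrating, we find
\[
D_0\le4l+8l\log\frac{r_0}{2l}\le8l\log\frac{r_0}l ,
\]
which contradicts the assumption. \qed

\end{document}
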